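\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\De}{\Delta}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\lam}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\om}{\omega}
\newcommand{\ti}{\widetilde}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\bn}{\mathbf n}
\newcommand{\bN}{\mathbf N}
\newcommand{\bv}{\mathbf v}
\newcommand{\bg}{\mathbf g}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
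\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1.}}

\begin{document}
\title[Anomalous dissipation by Langmuir collapse]{Anomalous dissipation by Langmuir collapse for the scalar Zakharov system in dimension $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1972 Zakharov proposed that wave collapse dissipates Langmuir waves even when the damping is negligible at their original wavelength. We prove this for open sets of radial data of the scalar Zakharov system in dimension $3$. Without damping, these solutions blow up at a time $T$ on the scale $(T-t)^{2/3}$. For damping rates $\ga_j(|\na|)$ tending to zero, the mass dissipated in the collapse stays bounded away from zero if and only if $\int_1^\infty\ga_j(k)k^{-5/2}\ud k$ does. For viscosity and for damping of Landau type, all but a prescribed small fraction of the mass is lost in a time interval shrinking to $T$.

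The result applies near the first of the asymptotically self-similar solutions constructed by Yin. For that solution the inviscid limit exists past the singularity, and its Langmuir field is identically zero for $t>T$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Setting of the problem}
We study the damped Zakharov system in $\R^3$,
\begin{equation}\label{eq:Z}
\begin{cases}
i\p_t\psi+\De\psi+i\ga(|\na|)\psi=n\psi,\\
\p_{tt}n-\De n=\De|\psi|^2 .
\end{cases}
\end{equation}
Here $\psi$ is the envelope of the Langmuir field, $n$ is the ion density fluctuation, and $\ga(k)\ge0$ is the damping rate at wave number $k$. The mass, which measures the energy of the Langmuir oscillations, satisfies
\begin{equation}\label{eq:mass}
\frac{\mathrm d}{\mathrm dt}\|\psi\|_2^2=-2\|\ga(|\na|)^{1/2}\psi\|_2^2 .
\end{equation}

In a plasma, Landau damping acts only on very short waves, while weakly nonlinear interactions move the mass towards long ones. Zakharov \cite{Z72} introduced collapse to explain how the mass is nevertheless absorbed. A density cavity traps a finite mass and shrinks in finite time to the damping scale, where the mass burns out. The amount absorbed should therefore not tend to zero with the damping. In the language of fluid turbulence, this is a dissipative anomaly. See \cite{ZK12} for a review.

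For $\ga=0$, the formation of singularities is now established. Self-similar solutions in dimension $2$ were found by Glangetas and Merle \cite{GM94}, and Ghoul, Liu and Masmoudi \cite{GLM} proved their stability for small values of the parameter. Krieger and Schmid \cite{KS} treated dimension $4$. Merle \cite{M96} showed that radial solutions of negative energy in dimensions $2$ and $3$ blow up in finite or infinite time, and Liu \cite{Liu} has excluded the second possibility. In dimension $3$, the collapse is expected to occur on the supersonic scale $(T-t)^{2/3}$ \cite{ZS81,MK89,LPSSW}. Yin \cite{Yin} constructed solutions of this kind from the profiles $(P_k,N_k)$ of Masselin \cite{Ma01}, and left their stability open.

These results do not say whether the singularity dissipates. Blow up alone does not decide the question. For nonlinear Schr\"odinger equations, computations indicate that a single collapse absorbs no mass in the limit \cite{EM,Ru}. Existence theorems for a Zakharov system with Landau damping are given in \cite{BCGG}, but we know of no earlier proof of Zakharov's prediction. One has to follow the damped solution down to the damping scale, uniformly as that scale tends to zero, and then through a stage in which the damping is of leading order.

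\medskip
Fix $C_0\ge1$. A function $\ga:[0,\infty)\to[0,\infty)$ is \emph{admissible} if it is nondecreasing and $\ga(k)\le C_0(1+k^2)$. A \emph{vanishing damping} is a sequence of admissible $\ga_j$ tending to $0$ pointwise. Set
\[
I(\ga)=\int_1^\infty\ga(k)k^{-5/2}\ud k\in[0,\infty].
\]
The phase space for $(\psi,n,\p_tn)$ is the radial subspace $\cX$ of $H^8\times H^7\times H^6$, with $n$ real. We use the rescaling
\[
\cR_\lam(\psi,n_0,n_1)=\big(\lam^{3/2}\psi(\lam\cdot),\ \lam^2n_0(\lam\cdot),\ \lam^{7/2}n_1(\lam\cdot)\big).
\]
If $-\De+n$ has a negative eigenvalue, we write $-\ka[n]^2$ for the lowest one, with $\ka[n]>0$, and $\phi[n]$ for its positive $L^2$-normalized eigenfunction. Let $\cC$ be the cone of real radial $n\in H^6$ whose mean over $\{|x|<r\}$ is nondecreasing in $r$. A \emph{cavity} is a pair $(N_0,N_1)\in\cC\times\cC$ such that $N_0\in H^7$ and $-\De+N_0$ has a negative eigenvalue. For example, $(-ae^{-|x|^2},0)$ is a cavity for large $a$.

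\begin{thm}\label{thm:main}
Let $M>0$, $0<\te<\frac12$, and let $(N_0,N_1)$ be a cavity. There are $\de_0,c,C>0$ such that, for $0<\lam<\de_0$, the following holds for every datum in the open set
\[
\cO=\Big\{(\psi_0,n_0,n_1)\in\cX:\ \inf_{\beta\in\R}\big\|\cR_\lam(\psi_0,n_0,n_1)-(e^{i\beta}\sqrt M\phi[N_0],N_0,N_1)\big\|_{\cX}<\de_0\Big\}.
\]
\begin{enumerate}
\item The solution with $\ga=0$ blows up at a time $T<\infty$. For $0\le t<T$, the quantities $(T-t)^{2/3}\|\na\psi(t)\|_2$ and $(T-t)^{1/3}\|n(t)\|_2$ lie in $[c,C]$, and
\[
\int_{|x|\ge C(T-t)^{2/3}}|\psi(t)|^2\ud x\le\te M .
\]
\item Let $\ga_j$ be a vanishing damping, and let $(\psi_j,n_j)$ solve \eqref{eq:Z} with $\ga=\ga_j$ and with data converging in $\cX$ to $(\psi_0,n_0,n_1)$. Let $t_j$ be the first time at which either $\|\psi_j\|_2^2=\te M$ (burn-out) or the solution blows up. Then $t_j\to T$, and the dissipated mass $\cD_j=2\int_0^{t_j}\|\ga_j(|\na|)^{1/2}\psi_j\|_2^2\ud t$ satisfies, for large $j$,
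\begin{equation}\label{eq:D}
c\min\{1,I(\ga_j)\}-o(1)\le\cD_j\le C\,I(\ga_j).
\end{equation}
The mass dissipated on $[0,T']$ tends to $0$ for every $T'<T$.
\item If $I(\ga_j)\to\infty$, then burn-out occurs for all large $j$, and $\cD_j\to\|\psi_0\|_2^2-\te M$. If $I(\ga_j)\to0$, then blow up occurs for all large $j$, and $\cD_j\to0$.
\end{enumerate}
\end{thm}

For Yin's solution with the first profile, the whole mass is dissipated.

\begin{thm}\label{thm:yin}
Let $(\psi,n)$ be the solution of \cite[Theorem 1.1]{Yin} with $k=1$, and let $M$ be its mass. For every $\te\in(0,\frac12)$, conclusions (1)--(3) of Theorem \ref{thm:main} hold on a neighborhood in $\cX$ of its initial datum. For this datum itself, and any vanishing damping with $I(\ga_j)\to\infty$, there are times $s_j\to T$ with $\|\psi_j(s_j)\|_2\to0$.
\end{thm}

\begin{cor}\label{cor:visc}
For $\ga(k)=\nu k^2$ with $0<\nu\le1$, all solutions $(\psi_\nu,n_\nu)$ in $\cX$ are global. For a fixed datum in $\cO$ and every $0<\tau<T$,
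\[
\liminf_{\nu\to0}\ 2\nu\int_{T-\tau}^{T+\tau}\|\na\psi_\nu\|_2^2\ud t\ge\|\psi_0\|_2^2-\te M,
\]
and $\|\na\psi_\nu\|_2$ is comparable to $\nu^{-2}$ at the burn-out time as $\nu\to0$. For the datum of Theorem \ref{thm:yin}, $\psi_\nu(t)\to\psi(t)$ in $L^2$ if $t<T$, and $\psi_\nu(t)\to0$ in $L^2$ if $t>T$. In that case $2\nu\|\na\psi_\nu\|_2^2\ud t\rightharpoonup M\de_{T}$.
\end{cor}

\begin{rem}
Landau damping with Debye wave number $K$ is modeled by $\ga(k)=K^2g(k/K)$, where $g\not\equiv0$ is nondecreasing, $0\le g(s)\le C_0s^2$, and $g(s)=o(s^2)$ as $s\to0$. This damping vanishes as $K\to\infty$, and $I(\ga)\gtrsim K^{1/2}$, so burn-out occurs. For $\ga=\nu k^s$ with $0\le s\le2$, the collapse dissipates anomalously exactly when $s\ge\frac32$.
\end{rem}

\begin{rem}
There is no forcing, and $\cO$ contains smooth compactly supported data. Theorem \ref{thm:yin} also shows that the rate and the mass concentration of Yin's solution are stable under radial perturbations. We do not claim convergence of the perturbed solutions to a profile. Non-radial perturbations and the vector system are not treated.
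\end{rem}

\subsection{Strategy of the proof}
After applying $\cR_\lam$ and dividing time by $\lam^{3/2}$, the system \eqref{eq:Z} becomes
\begin{equation}\label{eq:Zs}
i\ep\p_tu=\big(-\De+n-i\Ga(|\na|)\big)u,\qquad \p_{tt}n-\ep^2\De n=\De|u|^2,
\end{equation}
with $\ep=\lam^{1/2}$ and $\Ga(k)=\lam^2\ga(k/\lam)$. The function $\Ga$ is admissible if $\lam\le1$. If $u$ follows the ground state of the cavity as $\ep\to0$, we obtain the reduced system
\begin{equation}\label{eq:red}
\p_{tt}n=\De\rho,\qquad\rho=m(t)\,\phi[n]^2 .
\end{equation}
With constant $m$, this is the adiabatic supersonic approximation of the physics literature \cite{ZS81,MK89}. During burn-out $m$ changes by a large factor, so linearization around a self-similar profile is not available.

\step1 Collapse of the reduced system for an arbitrary mass function. The cone $\cC$ is invariant under \eqref{eq:red}. This follows from a convexity property of the ground state in the variable $|x|^2$, in the spirit of the comparison results in \cite{GrM}. The curvature of $n$ at the origin defines a length $\mu$. Comparison in time shows that the well accumulates strength at least $\frac13$ per unit of $\log(r/\mu)$, which exceeds the Hardy constant $\frac14$. Hence the ground state lives at scale $\mu$, and $-\dot\mu$ is comparable to $\mu^{-1/2}$. After a transient, the constants do not depend on the data.

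\step2 Estimates for the damped system. We project $u$ on the instantaneous ground state of the non-self-adjoint operator in \eqref{eq:Zs}. The self-adjoint version of this projection is used in \cite{GLM}. The corrector of the adiabatic theorem \cite{Ka,AFGG} shows that the remainder grows by $O(\ep^{1/2})$ in a bounded time. The failure of orthogonality of the projection is controlled by the dissipation itself.

\step3 Iteration. We follow a solution of \eqref{eq:red} until the scale has shrunk by a fixed factor, and then rescale. The part of the error near the origin is absorbed into a new element of $\cC\times\cC$. The remote part hardly affects the ground state and is contracted by the next rescaling. The stage at scale $\lam$ dissipates about $\lam^{3/2}\ga(1/\lam)$, and the sum over the stages gives $I(\ga)$.

\subsection{Notation}
All functions are radial. We write $r=|x|$, $\si=r^2/2$ and $\langle f,g\rangle=\int\bar fg$. A prime denotes $\p_\si$ and a dot denotes $\p_t$. We put
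\[
Q[n]=-r^{-3}\int_0^rn(s)s^2\ud s,\qquad h[n]=-Q[n]'.
\]
Then $n=-\operatorname{div}(xQ)=-3Q+2\si h$, and $\cC=\{h\ge0\}$. On $\cC$ we have $Q\ge0$.

We use $\|f\|_{H^k}=\|(1-\De)^{k/2}f\|_2$. For pairs $\bn=(n,\dot n)$ let
\[
\|\bn\|_{Y^k}=\|n\|_{H^k}+\|\dot n\|_{H^k},\qquad|\bn|_\ep=\|\bn\|_{Y^6}+\ep\|\na n\|_{H^6}.
\]
The map $\cR_\lam$ acts on pairs, and $\|\cR_\lam\bn\|_{Y^k}\le\lam^{1/2}\|\bn\|_{Y^k}$ for $\lam\le1$. For $B\ge1$ let
\[
\cP_B=\{n:\|n\|_{H^6}\le B,\ \ka[n]\ge1/B\},\qquad
\cK_B=\{\bn\in\cC\times\cC:\|\bn\|_{Y^6}\le B,\ n\in\cP_B\}.
\]
A constant is \emph{absolute} if it depends only on $M,\te,C_0$ and the cavity in Theorem \ref{thm:main}. The symbols $c,C,\lesssim,\approx$ refer to absolute constants. Any further dependence is shown by subscripts.

\section{Preliminaries}
\subsection{Cauchy theory}
\begin{lem}\label{lem:cauchy}
For admissible $\ga$ and data in $\cX$, \eqref{eq:Z} has a unique maximal solution in $C([0,T_{\max});\cX)$. Its norm is unbounded if $T_{\max}<\infty$. If the data converge in $\cX$ and $\ga_j\to\ga$ pointwise, the solutions converge in $C([0,T'];\cX)$ for every $T'<T_{\max}$. If $\ga=\nu k^2$ with $\nu>0$, then $T_{\max}=\infty$.
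\end{lem}
\begin{proof}
We avoid the loss of derivatives by a variant of the device in \cite{OT}. Let $L=-\De+n-i\ga(|\na|)$ and fix $b>1+\|n\|_\infty$. Then $L+b:H^{k+2}\to H^k$ is an isomorphism for $0\le k\le6$, with bounds depending only on $b$, $C_0$ and $\|n\|_{H^6}$. In terms of $W=(L+b)^4\psi$ the system reads
\begin{equation}\label{eq:W}
\dot W=-iLW+\sum_{l=0}^3(L+b)^l\,\dot n\,(L+b)^{-1-l}W,\qquad \ddot n-\De n=\De|(L+b)^{-4}W|^2 .
\end{equation}
This is a semilinear equation in $L^2\times H^7\times H^6$ whose nonlinearity is locally Lipschitz, uniformly in $\ga$. If $\ga_j\to\ga$ pointwise, the semigroups and the resolvents converge strongly. The contraction principle gives all assertions but the last.

Let $\ga=\nu k^2$ and suppose $T_{\max}<\infty$. By \eqref{eq:mass}, $\psi\in L^2_tH^1$, so $|\psi|^2\in L^1_tH^{1/2}$ and $n$ extends continuously to $T_{\max}$ in $H^{-1/2}$. Near $T_{\max}$, $n$ is thus a fixed $H^7$ function plus a function $g$ that is small in $H^{-1/2}$. Since $\|g\psi\|_{H^{-3/4}}\lesssim\|g\|_{H^{-1/2}}\|\psi\|_{H^{5/4}}$, the parabolic energy estimate in $H^{1/4}$ gives $\psi\in L^2_tH^{5/4}$. Hence $|\psi|^2\in L_t^1H^1$ and $n\in L^\infty_tL^2$. From $\|\psi\|_\infty^2\lesssim\|\psi\|_{H^1}\|\psi\|_{H^2}$ and the $H^1$ estimate we get $\psi\in L^2_tH^2$. Finally, if $\psi\in L^2_tH^k$ with $2\le k\le8$, then $(n,\dot n)\in L^\infty_t(H^{k-1}\times H^{k-2})$, and the $H^k$ estimate gives $\psi\in L^\infty_tH^k\cap L^2_tH^{k+1}$. So the $\cX$ norm is bounded, a contradiction.
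\end{proof}

\subsection{Spectral properties}
The lowest eigenvalue is simple, and $\ka[n]\lesssim\|n\|_2^2$ by the Gagliardo--Nirenberg inequality. By the Riesz formula, $n\mapsto\phi[n]$ is smooth from $H^6$ to $H^8$ where it is defined.

\begin{lem}\label{lem:gs}
Let $n,\bar n\in\cP_B$ and $\phi=\phi[n]$. The eigenvalue $-\ka[n]^2$ is at distance at least $2g_B>0$ from the rest of the spectrum. Moreover
\[
\phi\lesssim_Be^{-r/(2B)},\quad\|\phi\|_{H^8}+\|\langle x\rangle\phi\|_{H^4}\lesssim_B1,\quad\inf_{r\le R}\phi\gtrsim_{B,R}1,\quad\|\hat\phi\|_{L^2(|\xi|\ge k)}\gtrsim_{B,k}1,
\]
and
\begin{equation}\label{eq:lip}
\|\phi[n]-\phi[\bar n]\|_{H^6}\lesssim_B\|(n-\bar n)\phi[\bar n]\|_{H^4}.
\end{equation}
\end{lem}
\begin{proof}
Radial symmetry gives $|n|\lesssim B/r$, so $\cP_B$ is compact in $L^\infty$. This gives the uniform gap. The upper bounds follow from the maximum principle, elliptic regularity and interpolation. The lower bounds follow from compactness, because $\phi>0$ and $\hat\phi$ is real analytic.

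Let $\bar\phi=\phi[\bar n]$ and $g=(n-\bar n)\bar\phi=(-\De+n+\bar\ka^2)\bar\phi$. Pairing with $\phi$, and using $\langle\phi,\bar\phi\rangle\gtrsim_B1$, gives $|\ka^2-\bar\ka^2|\lesssim_B\|g\|_2$. Hence $\|(-\De+n+\ka^2)\bar\phi\|_{H^4}\lesssim_B\|g\|_{H^4}$. The component of $\bar\phi$ orthogonal to $\phi$ obeys the same bound in $H^6$. Both functions are positive and normalized, so \eqref{eq:lip} follows.
\end{proof}

\begin{lem}\label{lem:damped}
Let $n\in\cP_B$, and let $\Ga$ be admissible with $\Ga(1/\al)\le\al$, where $\al$ is small depending on $B$. Then $L=-\De+n-i\Ga(|\na|)$ has exactly one eigenvalue $\zeta$ inside the circle $|z+\ka^2|=g_B$, and its Riesz projection $\Pi$ has rank one. On the circle, $\|(L-z)^{-1}\|_{H^k\to H^{k+2}}\lesssim_B1$ for $0\le k\le6$. If $\Pi_0$ is the orthogonal projection on $\phi[n]$ and $\om=-\operatorname{Im}\zeta$, then
\begin{equation}\label{eq:om}
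|\zeta+\ka^2|\lesssim_B\al,\qquad\|\Pi-\Pi_0\|_{L^2\to L^2}\lesssim_B\om^{1/2},\qquad\Ga(k)\lesssim_{B,k}\om .
\end{equation}
\end{lem}
\begin{proof}
Let $L_0=-\De+n$ and $b=1+\|n\|_\infty$. We have $\|\Ga\|_{H^2\to H^{-2}}\lesssim\al$, and $(L+b)^{-1}$ maps $H^{-2}$ to $L^2$ by duality. So $(L+b)^{-1}-(L_0+b)^{-1}=i(L+b)^{-1}\Ga(L_0+b)^{-1}$ has norm $O_B(\al)$ on $L^2$. Perturbation theory for bounded operators and elliptic regularity give everything except the last two inequalities.

Let $\ti\phi$ be a normalized eigenfunction for $\zeta$. Then $\om=\|\Ga^{1/2}\ti\phi\|_2^2$, and $(L_0-\zeta)\ti\phi=i\Ga\ti\phi$ is $O(\om^{1/2})$ in $H^{-1}$. By the gap, $\ti\phi=a\phi+O_B(\om^{1/2})$ in $H^1$, with $|a|$ close to $1$. Since $L^*$ is the complex conjugate of $L$, we have $\Pi g=\ti\phi\int\ti\phi g\big/\int\ti\phi^2$. This gives the second inequality. We also obtain $\|\Ga^{1/2}\phi\|_2\lesssim_B\om^{1/2}$. The third inequality then follows from the monotonicity of $\Ga$ and Lemma \ref{lem:gs}.
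\end{proof}

\subsection{A tame estimate}
The coefficient of the first term on the right of \eqref{eq:tame} will matter.

\begin{lem}\label{lem:tame}
Let $n\in H^6$ and $u=p+w$, where $p,w\in H^8$ and $(-\De+n-i\Ga(|\na|))p=\zeta p$ for a real symbol $\Ga$. Suppose that $0<\mu\le1$ and $\|p\|_2+\|w\|_{H^8}+\mu^{1/2}\|n\|_2+\mu^2|\zeta|\le K$. Then, with $X=\|\De^3n\|_2$, we have $\|u\|_\infty+\|p\|_\infty\lesssim_K\mu^{-3/2}$ and
\begin{equation}\label{eq:tame}
\|\De^4|u|^2\|_2\le2\|u\|_\infty\|p\|_\infty X+C_K\,\mu^{-19/2}(1+\mu^{13/2}X)^{11/12}.
\end{equation}
\end{lem}
\begin{proof}
Applying $\cR_\mu$, we may assume $\mu=1$. Since $k^2\le|k^2-i\Ga(k)|$,
\[
\|\De^{l+1}p\|_2\le\|\De^l((\zeta-n)p)\|_2,\qquad 0\le l\le3 .
\]
For $l=0$ this gives $\|\De p\|_2\lesssim_K1+\|\De p\|_2^{3/4}$, so $\|p\|_{H^2}+\|u\|_{H^2}\lesssim_K1$. Let $Z=1+X+\|p\|_{H^8}$. For $a+b=6$ and $b\ge1$, interpolation of $n$ between $L^2$ and $H^6$, and of $p$ between $H^2$ and $H^8$, yields
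\[
\|\na^an\,\na^bp\|_2\le\|\na^an\|_3\|\na^bp\|_6\lesssim\|n\|_{H^{a+1/2}}\|p\|_{H^{b+1}}\lesssim_KZ^{11/12}.
\]
Hence $\|\De^4p\|_2\le\|p\|_\infty X+C_KZ^{11/12}$, and so $Z\lesssim_K1+X$. In the same way $\|\na^au\,\na^b\bar u\|_2\lesssim_KZ^{11/12}$ for $a+b=8$ and $1\le b\le4$. The Leibniz rule gives \eqref{eq:tame}.
\end{proof}

\section{Analysis of the reduced system}
For a solution of \eqref{eq:red} we write $h=h[n]$. In $h_0,\rho_0,U_0,S_0$, the subscript denotes the value at the origin. We set $\mu=h_0^{-1/4}$.

\begin{prop}\label{prop:red}
For every $B\ge1$ there are $\mu_B\in(0,1)$ and $T_B\ge1$ with the following property. Let $m:[0,\infty)\to[\te M,2M]$ be continuous. The solution of \eqref{eq:red} with data in $\cK_B$ stays in $\cC\times\cC$ on its maximal interval $[0,\bar T)$, and $\ka[n]$ is nondecreasing. There is a time $t_B$, with $1/T_B\le t_B<\bar T\le T_B$, such that $\|\bn\|_{Y^6}\lesssim_B1$ on $[0,t_B]$. On $[t_B,\bar T)$ the function $\mu$ decreases from $\mu_B$ to $0$, and
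\begin{equation}\label{eq:univ}
\rho_0\approx\mu^{-3},\quad-\dot\mu\approx\mu^{-1/2},\quad\ka\approx\mu^{-1},\quad\|\cR_\mu\bn\|_{Y^0}\lesssim1,\quad\ddot h_0\ge2\rho_0h_0 .
\end{equation}
\end{prop}

The point is that the constants in \eqref{eq:univ} depend neither on $B$ nor on $m$. We first prove a statement at a fixed time.

\begin{lem}\label{lem:cone}
Let $n\in H^6$ have a negative eigenvalue and let $m\in[\te M,2M]$. Put $\phi=\phi[n]$, $\rho=m\phi^2$, $f=-\phi'$ and $U=Q-\ka^2/3$. Then
\begin{equation}\label{eq:rho2}
h[\De\rho]=\rho''=2\rho h+S,\qquad S\ge2mf^2,\qquad S_0=\tfrac{16}5\rho_0U_0^2 .
\end{equation}
If $n\in\cC$, then $f$ is positive and nonincreasing, $U_0>0$, $\De\rho\in\cC$, and
\begin{equation}\label{eq:S}
\tfrac{16}5\rho U_+^2\le S\le S_0,\qquad\rho\ge\rho_0(1-2U_0\si),\qquad\rho_0\lesssim U_0^{3/2}.
\end{equation}
If $n\in\cC\cap\cP_B$, then $\rho''\gtrsim_{B,R}1$ for $r\le R$.
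\end{lem}
\begin{proof}
We have $Q[\De\rho]=-\rho'$. Since $n+\ka^2=-r^{-2}\p_r(r^3U)$, the eigenvalue equation is $\p_r(r^3f)=\phi\,\p_r(r^3U)$. Therefore $J=r^3(f-U\phi)$ satisfies
\[
\p_rJ=r^4Uf=rUJ+r^4U^2\phi,\qquad J(0)=0 .
\]
Thus $J\ge0$, $J=O(r^5)$ and $f(0)=U_0\phi(0)$. Differentiating $f=U\phi+r^{-3}J$ gives $\phi''=h\phi+3r^{-5}J$. This is \eqref{eq:rho2}, with
\[
S=2m\Big(f^2+3\phi\,r^{-5}\int_0^rs^4Uf\ud s\Big).
\]
Let $h\ge0$. Then $\phi$ is a positive convex function of $\si$ tending to $0$. So $f$ is positive and nonincreasing, and $U_0>0$. As $U$ is nonincreasing too, $S\le S_0$. Where $U(r)\ge0$, the integral is at least $r^5U(r)f(r)/5$. Together with $f\ge U\phi$, this gives the lower bound on $S$. The second inequality in \eqref{eq:S} is the convexity of $\rho$ in $\si$, and integrating it gives the third.

Finally, by Lemma \ref{lem:gs} there is $R_1=R_1(B,R)$ with $1\lesssim_{B,R}\phi(R)-\phi(R_1)\le R_1^2f(R)$. This proves the last assertion.
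\end{proof}

We use the following comparison principle. Suppose that $a,y\ge0$, $\ddot x\le ax_++g$ and $\ddot y\ge ay+g$. If $x\le y$ and $\dot x\le\dot y$ at some time, then both inequalities persist.

\begin{proof}[Proof of Proposition \ref{prop:red}]
The system \eqref{eq:red} is an ordinary differential equation in $H^6$. By Lemma \ref{lem:cone}, its Picard iterates stay in the closed convex cone $\cC\times\cC$, and so does the solution. Moreover $\p_t\ka^2=-\int\dot n\phi^2=-\int\dot Q\,x\cdot\na\phi^2\ge0$. By \eqref{eq:rho2},
\begin{equation}\label{eq:h}
\ddot h=2\rho h+S,\qquad\p_t^2(h_0^a)\ge2a\rho_0h_0^a\quad(a\ge1).
\end{equation}
The solution stays in $\cK_{2B}$ up to a time $\tau_B>0$. At that time $h_0\approx_B1$ and $\dot h_0\approx_B1$, by the last assertion of Lemma \ref{lem:cone}. From now on $t\ge\tau_B$. Since $H^6\subset C^4$, we have $|h-h_0|+|\dot h-\dot h_0|\lesssim\si\|\bn\|_{Y^6}$. Below, \emph{eventually} means that $h_0\ge\Lambda_B$, where $\Lambda_B$ depends only on $B$ and will be increased finitely many times.

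\step1 Upper bounds. Since $\rho\le\rho_0$ and $S\le S_0$, we have $\p_t^2(h-h_0)\le2\rho_0(h-h_0)$. Comparison with $C_B\si h_0$ gives
\begin{equation}\label{eq:hup}
h\le h_0(1+C_B\si).
\end{equation}
Hence $n-n(0)\le\frac52h_0r^2(1+C_B\si)$. The lowest eigenvalue of $-\De+n-n(0)$ is $3U_0$. Testing with the Gaussian ground state of $-\De+\frac52h_0r^2$, we find
\begin{equation}\label{eq:U0}
U_0\le(5h_0/2)^{1/2}+C_B .
\end{equation}
Next, $\De\rho=2\si\rho''+3\rho'$. Hardy's inequality and two integrations by parts give
\[
\|\De\rho\|_2^2\lesssim\int_0^\infty\si^{5/2}(\rho'')^2\ud\si\le\tfrac{15}4\sup\rho''\int_0^\infty\si^{1/2}\rho\ud\si\lesssim\sup\rho''.
\]
As $\rho$ is decreasing, $\rho\lesssim\si^{-3/2}$, so $\si\rho\lesssim\rho_0^{1/3}$. By \eqref{eq:hup}, $\sup\rho''\le2h_0(\rho_0+C_B\rho_0^{1/3})+S_0$.

Since $\dot h_0\gtrsim_B1$, the condition $h_0\le\Lambda$ can hold only for a time $O_{B,\Lambda}(1)$. During this time $\|\ddot n\|_2$ is bounded. Lemma \ref{lem:tame}, with $\mu=1$ and $w=0$, and Gronwall's inequality then give $\|\bn\|_{Y^6}\lesssim_{B,\Lambda}1$. So the solution exists until $h_0\to\infty$. Eventually
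\begin{equation}\label{eq:upper}
U_0^2\le\tfrac{45}{16}h_0,\qquad\ddot h_0\le11\rho_0h_0,\qquad\rho_0\lesssim\mu^{-3},\qquad\|\ddot n\|_2\lesssim\mu^{-7/2}.
\end{equation}

\step2 A lower bound near the origin. Let $d=h_0-h$. Take $\si\le1/C_B$, with $C_B$ as in \eqref{eq:hup}, so that $U\ge U_0-2h_0\si$. By \eqref{eq:S} and \eqref{eq:upper}, eventually
\[
\ddot d=2\rho d+2(\rho_0-\rho)h_0+S_0-S\le2\rho_0d_++C\rho_0\si h_0^{3/2}.
\]
By \eqref{eq:h}, $\si(Ch_0^{3/2}+C_Bh_0)$ is a supersolution. Comparing from the time when $h_0=\Lambda_B$, and then increasing $\Lambda_B$, we get $\dot d\lesssim\si h_0^{1/2}\dot h_0$. Thus there is an absolute $c_1>0$ such that eventually
\begin{equation}\label{eq:harnack}
\dot h\ge\dot h_0/2\qquad\text{for }\si\le c_1h_0^{-1/2}.
\end{equation}

\step3 The strength of the well. Let $\si_B=c_1\Lambda_B^{-1/2}$, with the present value of $\Lambda_B$. For fixed $\si\le\si_B$, regard $h$ and $\rho$ as functions of $\si$ and set
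\[
\Psi(\si)=\int_0^\si s\,h(s)\ud s,\qquad z=\si^2h_0 .
\]
For $z\ge c_1^2$, \eqref{eq:harnack} and $\dot h\ge0$ give
\begin{equation}\label{eq:Psi1}
\dot\Psi\ge\frac{c_1^2}4\,\frac{\dot z}z,\qquad\text{and so}\qquad\Psi\ge\frac{c_1^2}4\log\frac z{c_1^2}.
\end{equation}
We now improve the constant. We have $\ddot\Psi=\int_0^\si s\rho''\ud s=\rho_0-\rho+\si\rho'\le\rho_0$, while \eqref{eq:h} gives $\ddot\Psi\ge2\rho(\si)\Psi$. Hence $\rho(\si)\le\rho_0/(2\Psi(\si))$. By convexity, $\rho-\si\rho'\le2\rho(\si/2)$. Therefore, by \eqref{eq:Psi1},
\[
\ddot\Psi(\si)\ge\rho_0\Big(1-\frac1{\Psi(\si/2)}\Big)\ge\frac{11}{12}\rho_0\qquad\text{for }z\ge z_1,
\]
where $z_1\ge4c_1^2$ is absolute. So $E=e^{12\Psi}$ satisfies $\ddot E\ge11\rho_0E$, while $\ddot z\le11\rho_0z$. At the time when $z=z_1$ we have $E\ge1$ and, by \eqref{eq:Psi1}, $\dot E\gtrsim\dot z$. Comparison gives $z\lesssim E$, that is,
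\begin{equation}\label{eq:Psi2}
\Psi(\si)\ge\tfrac1{12}\log(\si^2h_0)-C\qquad(\si\le\si_B,\ z\ge z_1).
\end{equation}

\step4 Localization of the ground state. We return to the variable $r$. Let $R=\ell\mu$, where $\ell$ is a large absolute constant. Eventually $R^2/2\le\si_B$. We claim that
\begin{equation}\label{eq:claim}
U(2R)\le-c\mu^{-2}.
\end{equation}
We may assume $U(2R)\ge-\mu^{-2}$. Then $V=U-U(2R)$ satisfies $0\le V\le3\mu^{-2}$ on $[0,2R]$. An integration by parts gives $\Psi(R^2/2)\le\int_0^RVr\ud r$. So by \eqref{eq:Psi2},
\[
\int_\mu^RVr\ud r\ge\tfrac13\log\ell-C,
\]
with $C$ independent of $\ell$. Let $g$ be the continuous function that is constant on $[0,\mu]$, equals $r^{-1/2}$ on $[\mu,R]$, is linear on $[R,2R]$, and vanishes afterwards. Since $-\De+n+\ka^2\ge0$ and $g$ is nonincreasing,
\begin{align*}
0&\le\int_0^\infty r^2(\p_rg)^2\ud r+\int_0^\infty r^3U\,\p_r(g^2)\ud r\\
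&\le\tfrac14\log\ell+\tfrac73-\int_\mu^RVr\ud r-3U(2R)\int_0^\infty r^2g^2\ud r .
\end{align*}
As $\frac13>\frac14$, we can fix $\ell$ so that $U(2R)\int r^2g^2\ud r\le-1$. The integral is $O(R^2)$, and \eqref{eq:claim} follows.

Because $Q\ge0$, \eqref{eq:claim} gives $\ka\gtrsim\mu^{-1}$. For $r\ge2R$ we have $n+\ka^2=-3U+2\si h\gtrsim\mu^{-2}$, so the maximum principle gives $\phi\le\phi(0)e^{-c(r-2R)/\mu}$. Since $\|\phi\|_2=1$, we conclude that $\rho_0\gtrsim\mu^{-3}$.

\step5 Conclusion. Eventually $\ddot h_0\approx\rho_0h_0\approx h_0^{7/4}$. We multiply by $\dot h_0$, integrate, and increase $\Lambda_B$. This gives $\dot h_0\approx h_0^{11/8}$, that is, $-\dot\mu\approx\mu^{-1/2}$. In particular $\bar T\lesssim_B1$. Integrating the last bound in \eqref{eq:upper} gives $\|\dot n\|_2\le C_B+C\mu^{-2}$ and $\|n\|_2\le C_B+C\mu^{-1/2}$. A last increase of $\Lambda_B$ absorbs $C_B$, and then $\ka\lesssim\|n\|_2^2\lesssim\mu^{-1}$. We take $\mu_B=\Lambda_B^{-1/4}$.
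\end{proof}

\section{Estimates for the damped system}
\subsection{The adiabatic estimate}
For a solution of \eqref{eq:Zs}, let $\Pi(t)$ be the projection of Lemma \ref{lem:damped}. Write $p=\Pi u$ and $w=u-p$. Let $C_2=2(1+C_0)^4$.

\begin{lem}\label{lem:adi}
Let $B\ge1$, let $\al$ be small depending on $B$, and let $0<\ep\le\al$. Let $\Ga$ be admissible with $\Ga(1/\al)\le\al$. Let $(u,\bn)\in C([0,t_1];\cX)$ solve \eqref{eq:Zs}, with $t_1\le B$ and
\[
n\in\cP_B,\quad\|\bn\|_{Y^6}\le B,\quad\te M\le\|u\|_2^2\le2M,\quad\|w(0)\|_2\le\al,\quad\|\De^4w(0)\|_2\le1 .
\]
Then, on $[0,t_1]$, we have $\|u\|_{H^8}\lesssim_B1$ and
\begin{gather}
\|w(t)\|_2\le\|w(0)\|_2+C_B\ep^{1/2},\qquad\|w(t)\|_{H^8}\le C_2,\qquad t_1\Ga(k)\lesssim_{B,k}\ep,\label{eq:adi1}\\
\|w\|_{H^6}+\|u-a\phi[n]\|_{H^6}=o(1)\quad\text{for some }a(t)\in\mathbb C\text{ with }|a|=\|u\|_2 .\label{eq:adi2}
\end{gather}
Here $o(1)$ tends to $0$ with $\al$, uniformly for fixed $B$.
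\end{lem}
\begin{proof}
In this proof all constants may depend on $B$. The operator $-iL/\ep$ generates contractions on $L^2$. The analogue of \eqref{eq:W} and Gronwall's inequality therefore give $\|u\|_{H^8}\lesssim1$. Hence $\|\ddot n\|_{H^4}\lesssim1$.

Let $G=(L-\zeta)^{-1}(1-\Pi)=\frac1{2\pi i}\oint(L-z)^{-1}\frac{\mathrm dz}{z-\zeta}$. We differentiate the contour integrals, using $\dot\zeta=\operatorname{tr}(\dot n\Pi)=O(1)$. This shows that $\Pi,\dot\Pi,G,\dot G$ are bounded from $H^k$ to $H^{k+2}$ for $0\le k\le6$, and that $\ddot\Pi$ is bounded from $H^4$ to $H^6$. Since $\Pi=\Pi^4$ and $\dot\Pi=\dot\Pi\Pi+\Pi\dot\Pi$, both $\Pi$ and $\dot\Pi$ map $L^2$ to $H^8$. So do $G\dot\Pi\Pi$ and its time derivative. We have
\begin{equation}\label{eq:pw}
\dot p=-\tfrac i\ep\zeta p+\dot\Pi u,\qquad\dot w=-\tfrac i\ep Lw-\dot\Pi p-\dot\Pi w .
\end{equation}
Set $\ti w=w-i\ep G\dot\Pi p$. Then $\Pi\ti w=0$ and $\|\ti w-w\|_{H^8}\lesssim\ep$. As $\Pi\dot\Pi\Pi=0$, we have $(L-\zeta)G\dot\Pi p=\dot\Pi p$. Hence the term $\dot\Pi p$ cancels:
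\begin{equation}\label{eq:tw}
\p_t\ti w=-\tfrac i\ep L\ti w-\dot\Pi w+O_{H^8}(\ep).
\end{equation}
Since $\dot\Pi w=\Pi\dot\Pi w$, we have $\langle\ti w,\dot\Pi w\rangle=\langle(\Pi^*-\Pi)\ti w,\dot\Pi w\rangle$. By \eqref{eq:om},
\begin{equation}\label{eq:tw2}
\p_t\|\ti w\|_2\lesssim\om^{1/2}\|\ti w\|_2+\ep .
\end{equation}
As $\om\lesssim1$, this first gives $\|w\|_2\lesssim\al$, and so $\|p\|_2\approx1$. By \eqref{eq:pw}, $\p_t\|p\|_2\le-\ep^{-1}\om\|p\|_2+C$. Therefore
\[
\int_0^{t_1}\om\ud t\lesssim\ep,\qquad\int_0^{t_1}\om^{1/2}\ud t\lesssim\ep^{1/2}.
\]
With \eqref{eq:tw2} and \eqref{eq:om}, this proves the first and third bounds in \eqref{eq:adi1}. Also $\|u-\Pi_0u\|_2\lesssim\al^{1/2}$, and interpolation with the $H^8$ bound gives \eqref{eq:adi2}.

Finally, apply $(L+b)^4$ to \eqref{eq:tw}, for a fixed large $b$. The commutator with $\p_t$ contributes $O(\|\ti w\|_{H^6})=o(1)$, and $\|\dot\Pi w\|_{H^8}\lesssim\|w\|_2=o(1)$. So $\|(L+b)^4\ti w\|_2$ increases by at most $o(1)$. The operator $(L+b)^4-(-\De-i\Ga)^4$ is bounded from $H^6$ to $L^2$, and $k^2\le|k^2-i\Ga(k)|\le(1+C_0)(1+k^2)$. Hence $\|w(t)\|_{H^8}\le(1+C_0)^4+o(1)\le C_2$.
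\end{proof}

\subsection{Estimates on the high derivatives}
Let $\bar n$ be a solution given by Proposition \ref{prop:red}. From now on $\rho_0,h_0,\mu$ refer to $\bar n$. For $q\le\mu_B$, let $t_q\ge t_B$ be the time at which $\mu=q$.

\begin{lem}\label{lem:high}
There is an absolute constant $A_0$, and for each $B$ a number $q_B\in(0,\mu_B]$, such that the following holds for $q\le q_B$, $t_1\le t_q$ and $0\le\ep\le1$. Let $u\in C([0,t_1];H^8)$, and let $\ddot n-\ep^2\De n=\De|u|^2$ with $|\bn(0)|_\ep\le B$. Suppose that at each time $u=p+w$, where $(-\De+n-i\Ga)p=\zeta p$ and
\begin{equation}\label{eq:hyp}
\|\bn-\bar\bn\|_{Y^0}\le1,\quad|\zeta|\le2\ka[\bar n]^2,\quad\|p\|_2^2\le4M,\quad\|w\|_{H^8}\le C_2,\quad2\|u\|_\infty\|p\|_\infty\le\tfrac52\rho_0 .
\end{equation}
Then $|\bn|_\ep\le B_1$ on $[0,t_1]$, where $B_1=B_1(B,q)$. If $t_1=t_q$, then $|\cR_q\bn(t_q)|_{\ep\sqrt q}\le A_0$.
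\end{lem}

The lemma applies in particular to $\bar n$ itself, with $\ep=0$, $\Ga=0$ and $u=p=\sqrt m\,\phi[\bar n]$.

\begin{proof}
Let $X=\|\De^3n\|_2$ and $F=\|\De^4|u|^2\|_2$. Since $|\sin(\ep kt)|\le\ep kt$, Duhamel's formula gives
\begin{equation}\label{eq:duh}
X(t)\le C_B+\int_0^t(t-s)F\ud s,\qquad\|\De^3\dot n\|_2+\ep\|\na\De^3n\|_2\le C_B+2\int_0^tF\ud s .
\end{equation}
For $t\le t_B$, Lemma \ref{lem:tame} at scale $1$ gives $F\lesssim_B1+X$, so $X+F\lesssim_B1$. For $t\ge t_B$, by \eqref{eq:univ} that lemma applies at scale $\mu(t)$ with an absolute $K$. Young's inequality and $\rho_0\approx\mu^{-3}$ give
\[
F\le3\rho_0X+C_1\rho_0h_0^{13/8}
\]
with an absolute $C_1$. By \eqref{eq:h}, $y=4C_1h_0^{13/8}+C_Bh_0^{3/2}$ is increasing and satisfies $\ddot y\ge3\rho_0y+C_1\rho_0h_0^{13/8}$. Comparison from the time $t_B$ yields
\[
X\le y\lesssim\mu^{-13/2}(1+C_B\mu^{1/2}),\qquad F\lesssim\mu^{-19/2}(1+C_B\mu^{1/2}).
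\]
Since $-\dot\mu\approx\mu^{-1/2}$, the second quantity in \eqref{eq:duh} is at most $C\mu^{-8}(1+C_B\mu^{1/2})$. Under $\cR_q$, with $\ep$ replaced by $\ep\sqrt q$, the two quantities in \eqref{eq:duh} are multiplied by $q^{13/2}$ and $q^8$. They are then bounded by an absolute constant if $C_Bq^{1/2}\le1$. The $Y^0$ norm is controlled by \eqref{eq:univ} and \eqref{eq:hyp}.
\end{proof}

\section{Collapse and burn-out}
\subsection{Choice of the constants}
Let $\chi$ be a smooth cutoff, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. For $R\ge1$ define
\[
\cT_Rg=\chi(x/R)\,g-(x\cdot\na\chi)(x/R)\,Q[g],\qquad\text{so that}\qquad Q[\cT_Rg]=\chi(x/R)Q[g].
\]
From $Q[g](x)=-\int_0^1g(sx)s^2\ud s$ we get $\|Q[g]\|_{H^k}\le\|g\|_{H^k}$. Also $g-\cT_Rg$ vanishes for $r\le R$. Hence there is an absolute $C_3\ge1$ with
\begin{equation}\label{eq:cut}
\begin{gathered}
\|\cT_Rg\|_{H^6}\le C_3\|g\|_{H^6},\qquad\|\cT_Rg\|_\infty+\|h[\cT_Rg]\|_\infty\le C_3\|g\|_{H^4},\\
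\|g-\cT_Rg\|_{H^4}+R\,\|\langle x\rangle^{-1}(g-\cT_Rg)\|_{H^4}\le C_3\|g\|_{H^4}.
\end{gathered}
\end{equation}

We fix constants in the following order. Take $A\ge\max\{1,A_0\}$ such that $\ka\mu\ge1/A$ in \eqref{eq:univ}, and such that the given cavity satisfies $|(N_0,N_1)|_1\le A/2$ and $\ka[N_0]\ge1/A$. Put $B=3C_3A$. Take $q\le q_B$ with
\begin{equation}\label{eq:q}
q^{1/2}(3+T_B)C_3\le1 .
\end{equation}
Put $B_*=2\max\{B,B_1(B,q),T_B\}$. All these constants are now absolute. Lemmas \ref{lem:gs}, \ref{lem:damped} and \ref{lem:adi} will be used with $B_*$ in place of $B$. In the proof below we choose $R$ large, then $\de$ small, then $\al$ small, and finally $\ep_0\le\al$ small.

A state $(u,\bn)\in\cX$ with parameters $(\ep,\Ga)$, where $\Ga$ is admissible, is \emph{prepared} if:
\begin{itemize}
\item[(P1)] $\ep\le\ep_0$, $\Ga(1/\al)\le\al$ and $\te M<\|u\|_2^2\le2M$;
\item[(P2)] $|\bn|_\ep\le A$ and $\bn=\bN+\bv$, where $\bN\in\cK_B$ and $\|\bv\|_{Y^4}+R\|\langle x\rangle^{-1}\bv\|_{Y^4}\le C_3\de$;
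\item[(P3)] $\|\De^4w\|_2\le1$.
\end{itemize}
By (P2), $n\in\cP_{B_*}$, so $w=(1-\Pi)u$ is defined.

\subsection{One stage of the collapse}
\begin{prop}\label{prop:stage}
Consider the solution of \eqref{eq:Zs} with a prepared initial state such that $\|w(0)\|_2\le\al$. It exists on an interval $[0,t_1]$, with $t_1\le T_B$, on which $n\in\cP_{B_*}$ and the conclusions of Lemma \ref{lem:adi} hold. Moreover $\|u\|_2^2>\te M$ on $[0,t_1)$, and one of the following holds.
\begin{enumerate}
\item $\|u(t_1)\|_2^2=\te M$.
\item $t_1\ge1/T_B$, and $\cR_q(u,\bn)(t_1)$ is prepared, with parameters $\ep\sqrt q$ and $q^2\Ga(\cdot/q)$. Its remainder is the rescaling of $w(t_1)$.
\end{enumerate}
\end{prop}
In the second case we call the stage \emph{complete}.

\begin{proof}
Let $m(t)=\|u(t)\|_2^2$ until this quantity reaches $\te M$ or the solution ceases to exist. Extend $m$ continuously by a constant afterwards. Let $\bar n$ solve \eqref{eq:red} with this $m$ and with data $\bN$. By Proposition \ref{prop:red} and Lemma \ref{lem:high}, $\bar n\in\cP_{B_*}$ and $\ka[\bar n]\ge1/B$ on $[0,t_q]$. Let $t_1$ be the smaller of $t_q$ and the first time at which $m=\te M$.

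\step1 Comparison with the reduced system. Consider an initial subinterval of $[0,t_1]$ on which the solution exists and
\begin{equation}\label{eq:boot}
\|\bn-\bar\bn\|_{Y^4}\le\de^{1/2},\qquad|\bn|_\ep\le B_* .
\end{equation}
There $n\in\cP_{B_*}$, so Lemma \ref{lem:adi} applies. By \eqref{eq:adi2} and \eqref{eq:lip}, both $\|u\|_\infty$ and $\|p\|_\infty$ equal $\rho_0^{1/2}+O(\de^{1/2})+o(1)$, and $\rho_0\gtrsim1$. Together with \eqref{eq:om} and \eqref{eq:adi1}, this gives \eqref{eq:hyp}. Hence $|\bn|_\ep\le B_1\le B_*/2$.

Write $\bv=(v_0,v_1)$ and $d=n-\bar n-v_0-tv_1$. Then $d$ has zero Cauchy data and
\[
\ddot d=\ep^2\De n+\De\big(|u|^2-m\phi[n]^2\big)+m\De\big(\phi[n]^2-\phi[\bar n]^2\big).
\]
The first two terms are $o(1)$ in $H^4$. By Lemma \ref{lem:gs} and (P2), the $H^4$ norm of the third is at most
\[
C\|(d+v_0+tv_1)\phi[\bar n]\|_{H^4}\lesssim\|d\|_{H^4}+\de/R .
\]
Gronwall's inequality gives $\|(d,\dot d)\|_{Y^4}\le C\de/R+o(1)$, with $C$ independent of $R$ and $\de$. We fix $R\ge C$. For $\al$ small depending on $\de$, we obtain
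\begin{equation}\label{eq:close}
\|\bn-\bar\bn\|_{Y^4}\le(3+T_B)C_3\de .
\end{equation}
For small $\de$, both bounds in \eqref{eq:boot} are improved. By continuity and Lemma \ref{lem:cauchy}, the solution exists and satisfies these estimates on $[0,t_1]$.

\step2 Return to the cone. Suppose that (1) fails. Then $t_1=t_q\ge1/T_B$. Let $\bN^*=\cR_q\bar\bn(t_q)$ and $\bg=\cR_q\bn(t_q)-\bN^*$. By Lemma \ref{lem:high}, \eqref{eq:close} and \eqref{eq:q},
\[
|\cR_q\bn(t_q)|_{\ep\sqrt q}\le A,\qquad\bN^*\in\cK_A,\qquad\|\bg\|_{Y^6}\le2A,\qquad\|\bg\|_{Y^4}\le\de .
\]
By the last assertion of Lemma \ref{lem:cone}, $\p_t^2h[\bar n]\gtrsim_R1$ for $r\le2R$ and $t\le t_q$. So both components of $\bN^*$ satisfy $h\ge c_R>0$ for $r\le2R$, where $c_R$ does not depend on $\de$. For both components of $\cT_R\bg$, the function $h$ is supported in $r\le2R$ and bounded by $C_3\de$. If $\de$ is small, it follows that $\bN^*+\cT_R\bg\in\cK_B$. By \eqref{eq:cut}, the decomposition
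\[
\cR_q\bn(t_q)=(\bN^*+\cT_R\bg)+(\bg-\cT_R\bg)
\]
satisfies (P2).

\step3 The remaining conditions. By \eqref{eq:adi1}, $q^2\Ga(1/(q\al))\le C_\al\ep\le\al$ if $\ep_0$ is small. This gives (P1). The rescaling of $\Pi(t_1)$ and the projection attached to the new state are rank-one Riesz projections of the same operator. Both are within $o(1)$ of the same orthogonal projection. Their product is thus nonzero, so they coincide. The new remainder is therefore the rescaling of $w(t_1)$, and $\De^4$ of it has norm at most $q^8C_2$. We may assume that $q_B^8C_2\le1$ in Lemma \ref{lem:high}, and (P3) follows.
\end{proof}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem \ref{thm:main}]
We treat $\ga=0$ as a special vanishing damping. Apply $\cR_\lam$ to the datum of $(\psi_j,n_j)$. If $\de_0$ is small and $j$ is large, then (P1) holds, and (P2) holds with $\bN=(N_0,N_1)$. By the resolvent identity and dominated convergence, the initial remainders converge in $H^8$ to $(1-\Pi_0)u(0)$, where $u(0)$ and $\Pi_0$ belong to the limiting datum. This limit is $O(\de_0)$ in $H^8$. So (P3) holds and $\|w(0)\|_2\le\al/2$.

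We iterate Proposition \ref{prop:stage}. Stage $i\ge0$ has scale $\lam_i=q^i\lam$ and parameter $\ep_i=\lam_i^{1/2}$. Rescaling preserves $\|w\|_2$. By \eqref{eq:adi1}, at the start of every stage
\[
\|w\|_2\le\al/2+C\sum_{i\ge0}\lam_i^{1/4}\le\al
\]
if $\de_0$ is small. So either burn-out occurs in some stage, or all the stages are complete.

In the original variables, stage $i$ lasts at most $C\lam_i^{3/2}$, and at least $c\lam_i^{3/2}$ if it is complete. During this stage, \eqref{eq:adi2}, Lemma \ref{lem:gs} and $\ka\lesssim\|n\|_2^2$ give
\begin{equation}\label{eq:sizes}
\|\na\psi_j\|_2\approx\lam_i^{-1},\qquad\|n_j\|_2\approx\lam_i^{-1/2},\qquad\int_{|x|\ge C\lam_i}|\psi_j|^2\ud x\le\te M .
\end{equation}
If all the stages are complete, the solution blows up at the sum $t_j$ of their durations, and $t_j-t\approx\lam_i^{3/2}$ during stage $i$. This is the case for $\ga=0$, because the mass is conserved. Thus (1) is proved.

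In both cases $t_j-t\lesssim\|n_j(t)\|_2^{-3}$ for $t<t_j$. Fix $T'<T$. By Lemma \ref{lem:cauchy}, the damped solutions converge on $[0,T']$, and the mass they lose there tends to $0$. Hence
\[
T'\le\liminf t_j\le\limsup t_j\le T'+C(T-T').
\]
Letting $T'\to T$ gives $t_j\to T$.

Let $d_i=\lam_i^{3/2}\ga_j(1/\lam_i)$. In the variables of stage $i$, the mass decreases at the rate
\[
2\lam_i^{3/2}\int\ga_j(|\xi|/\lam_i)\,|\hat u|^2\ud\xi .
\]
By \eqref{eq:adi2} and Lemma \ref{lem:gs}, $\|\hat u\|_{L^2(|\xi|\ge1)}\gtrsim1$. So a complete stage dissipates at least $cd_i$. On the other hand, $\|u\|_{H^2}\lesssim1$. Splitting the integral at $|\xi|=q^{-l}$, $l\ge0$, shows that stage $i$ dissipates at most
\begin{equation}\label{eq:dup}
C\sum_{l\ge0}q^{5l/2}d_{i+l}.
\end{equation}
Since $\ga_j$ is nondecreasing and $\ga_j(1/\lam)\to0$,
\[
\sum_{i\ge0}d_i\approx\int_{1/\lam}^\infty\ga_j(k)k^{-5/2}\ud k,\qquad\int_1^{1/\lam}\ga_j(k)k^{-5/2}\ud k\to0 .
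\]
Summing \eqref{eq:dup} gives $\cD_j\lesssim I(\ga_j)$. If all the stages are complete, then $\cD_j\ge cI(\ga_j)-o(1)$. Otherwise $\cD_j=\|\psi_j(0)\|_2^2-\te M\ge c$. This proves \eqref{eq:D}. As $\cD_j\le2M$, the first case is impossible for large $j$ if $I(\ga_j)\to\infty$. The second is impossible for large $j$ if $I(\ga_j)\to0$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:yin}]
We use the following facts from \cite[Theorem 1.1 and Section 2.2]{Yin} and \cite{Ma01}. The first profile $(P,N)$ is smooth, with $P>0$ and $\De P=(1+N)P$. All derivatives of $P$ decay exponentially, and $|\p_r^lN|\lesssim_l(1+r)^{-2-l}$. Moreover
\begin{equation}\label{eq:P0}
\frac{14}9<P(0)^2<\frac{44}9,\qquad N(0)=\frac{9P(0)^2}{14-9P(0)^2}.
\end{equation}
The solution lies in every $H^l$ for $t<T$. With $\lam=(T-t)^{2/3}$, in every $H^l$ as $t\to T$,
\[
e^{-i(T-t)^{-1/3}}\lam^{3/2}\psi(t,\lam\cdot)\to P(\cdot/\sqrt3),\qquad\lam^2n(t,\lam\cdot)\to N_0:=\tfrac13N(\cdot/\sqrt3).
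\]

Thus $P(\cdot/\sqrt3)=\sqrt M\phi[N_0]$ and $\ka[N_0]^2=\frac13$. The functions $\lam^2n(t+\lam^{3/2}s,\lam x)$ converge in $C([0,\frac12];H^l)$ to
\[
n^*(s,x)=(1-s)^{-4/3}N_0\big((1-s)^{-2/3}x\big).
\]
By \eqref{eq:Zs} their second derivatives in $s$ converge, and hence so do the first. So $n^*$ solves \eqref{eq:red} with $m=M$, and by self-similarity it does so for all $s<1$. With $N_1=\p_sn^*(0)$, the state $\cR_\lam(\psi,n,\p_tn)(t)$ converges in $\cX$ to $(\sqrt M\phi[N_0],N_0,N_1)$, up to the phase of $\psi$.

We check that $(N_0,N_1)$ is a cavity. For $n^*$ we have
\[
h(s,\si)=(1-s)^{-8/3}h\big(0,(1-s)^{-4/3}\si\big),\qquad\rho''(s,\si)=(1-s)^{-14/3}\rho''\big(0,(1-s)^{-4/3}\si\big).
\]
At $s=\si=0$, the equation $\p_s^2h=\rho''$ and \eqref{eq:rho2} give
\[
\big(\tfrac{88}9-2P(0)^2\big)h_0=\tfrac{16}5P(0)^2U_0^2,\qquad U_0=-\tfrac19(N(0)+1).
\]
By \eqref{eq:P0}, $U_0>0$ and $h_0>0$. Integrating $\p_s^2h=\rho''$ from $s=-\infty$ gives
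\[
h[N_0](\si)=\int_{-\infty}^0|s|\,\rho''(s,\si)\ud s,\qquad h[N_1](\si)=\int_{-\infty}^0\rho''(s,\si)\ud s .
\]
Suppose that $h[N_0]$ has a first zero $\si_*$. By \eqref{eq:rho2}, $\rho''(0,\cdot)>0$ on $[0,\si_*)$, so the first integral is positive at $\si_*$. This is a contradiction. Hence $h[N_0]>0$ and $\rho''>0$ everywhere, and then $h[N_1]>0$.

Given $\te$, the solution therefore lies in one of the sets $\cO$ at some time $t_0<T$. We apply Lemma \ref{lem:cauchy} on $[0,t_0]$ and Theorem \ref{thm:main} afterwards. The mass dissipated before $t_0$ tends to $0$. It is also $O(I(\ga_j))$, because $\ga(k)\lesssim I(\ga)(1+k)^{3/2}$. This proves the first assertion. The second follows by a diagonal argument as $\te\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:visc}]
Global existence is part of Lemma \ref{lem:cauchy}. Since $I(\nu k^2)=\infty$ and the mass is nonincreasing, the statements about limits follow from Theorems \ref{thm:main} and \ref{thm:yin}, applied to arbitrary sequences $\nu_j\to0$. Here $d_i=\nu\lam_i^{-1/2}$. Suppose that burn-out occurs in stage $i$. Summing \eqref{eq:dup} up to this stage gives $d_i\gtrsim1$, so $i\ge1$ for small $\nu$. Stage $i-1$ is complete, so $d_{i-1}\lesssim1$. Hence $\lam_i\approx\nu^2$, and \eqref{eq:sizes} gives $\|\na\psi_\nu\|_2\approx\nu^{-2}$.
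\end{proof}

\end{document}
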